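\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\title{Spectral Gaps for Lam\'e's Difference Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The closed spectral gaps of Lam\'e's difference equation are determined for every real degree, every modulus $k\in(0,1)$ and every irrational step. If the degree is not equivalent to an integer, all gaps allowed by gap labelling are open and the spectrum is a Cantor set. For integer degree $\ell\ge0$ the open gaps are exactly those with labels $\pm1,\dots,\pm\ell$. This solves the dry ten martini problem for the difference Lam\'e operator and is the quasi-periodic form of the theorem of Ince and Erd\'elyi. For the self-adjoint operators of complex degree the Lebesgue measure of the spectrum is also found exactly.
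\end{abstract}

\section{Introduction}

Lam\'e's difference equation (Sklyanin \cite{Sk}, Krichever and Zabrodin \cite{KZ}) reads
\begin{gather}\label{I:diff}
\Theta(z-2\nu\gamma)\,w(z+2\gamma)+\Theta(z+2\nu\gamma)\,w(z-2\gamma)=E\,\Theta(z)\,w(z).
\end{gather}
Here $\Theta$ is Jacobi's theta function of modulus $k\in(0,1)$, which is positive on $\R$ and has period $2K$. The degree $\nu$ is real, $0<\gamma<K$, and $E$ is the spectral parameter. We use the notation $K$, $K'$, $k'$, $\sn$, $\cn$, $\dn$ of Whittaker and Watson \cite{WW}. Equation \eqref{I:diff} is the eigenvalue equation for a generator of the Sklyanin algebra and for the two-particle Hamiltonian of Ruijsenaars \cite{Ru}. As $\gamma\to0$ it turns into Lam\'e's differential equation
\begin{gather}\label{I:lame}
w''+\big(h-\nu(\nu+1)k^2\sn^2z\big)w=0 .
\end{gather}

The main fact in the Floquet theory of \eqref{I:lame} goes back to Ince \cite{In} and Erd\'elyi \cite{Er}; see Magnus and Winkler \cite[Chapter~7]{MW}. For $\nu\ge-\frac12$, the $m$th spectral gap is closed if and only if $\nu\in\{0,1,\dots,m-1\}$. Volkmer \cite[Section~5]{V} obtained the pattern of closed gaps for integer $\nu$ by comparing Floquet eigenvalues with Lam\'e--Wangerin eigenvalues.

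The same question for \eqref{I:diff} is of a different nature. On a progression $x+2\gamma\Z$ the equation is the eigenvalue problem for a Jacobi matrix, and this matrix is quasi-periodic when $\alpha=\gamma/K$ is irrational. Its possible gaps carry labels $m\in\Z\setminus\{0\}$ and lie densely in the spectrum. Krichever and Zabrodin \cite{KZ} discovered that for a positive integer $\nu$ and generic step there are nevertheless only $2\nu$ gaps. Zabrodin \cite{Za} contrasts this with the Cantor spectrum of a generic quasi-periodic operator, and Haese-Hill, Halln\"as and Veselov \cite[Section~5]{HHV} propose the study of the spectrum of the difference Lam\'e operator as a problem. We know of no earlier result on the gaps for non-integer degree and irrational $\alpha$.

The question whether every label belongs to an open gap is called the dry ten martini problem. For the almost Mathieu operator, Cantor spectrum was proved by Avila and Jitomirskaya \cite{AJ}. Openness of all gaps was proved by Avila, You and Zhou \cite{AYZ} for non-critical coupling, and is proved in the preprint of Borgnia and Faust \cite{BF} for critical coupling. Other recent preprints treat the extended Harper model \cite{EH} and Schr\"odinger operators of type~I \cite{Ge,LXZ}. These results concern Schr\"odinger operators or trigonometric coefficients, and they do not cover \eqref{I:diff}.

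In this paper we solve the problem for \eqref{I:diff}, with no arithmetic condition on the irrational number $\alpha$ or on $\nu$. Call two degrees equivalent if they are related by the symmetries $\nu\mapsto-1-\nu$ and $\nu\mapsto\nu+1/\alpha$ of the Jacobi matrix. Then \emph{the gap with label $m$ is closed if and only if $\nu$ is equivalent to one of $0,1,\dots,|m|-1$} (Theorem~\ref{F:main}). In particular, the spectrum is a Cantor set unless $\nu\in\Z+\alpha^{-1}\Z$. The theorem also covers the complex degrees for which the Jacobi matrix is real, and two limiting cases in which its coefficient has real zeros.

Section~\ref{F} contains the definitions, the statement of the theorem and the properties of the Floquet exponent. In Section~\ref{M} we locate the poles of the spectral moments, and in Section~\ref{G} we settle the case of integer degree. The proof for all other degrees occupies Sections~\ref{P}, \ref{AC} and~\ref{L}. We multiply two Floquet solutions belonging to complex conjugate values of $E$. A linear combination of such products continues analytically across the singular line $\Im z=K'$ and has exactly $2|m|$ zeros per period. The bound on the number of zeros gives compactness, and it takes the place of small divisor estimates. In Section~\ref{S} we apply the theorem to compute the measure of the spectrum for complex degree. The result is an elliptic version of the Aubry--Andr\'e formula for the almost Mathieu operator \cite{AK,AMS}.

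To the best of our knowledge Theorems~\ref{F:main} and~\ref{S:t} are new, apart from the finite-gap property for integer degree and the number of gaps for generic step, which are due to \cite{KZ}. Several ideas are borrowed. Products of solutions go back to Hermite. Ruling out a closed gap by a parity argument is Ince's method, which Puig \cite{Pu} carried over to quasi-periodic operators. The plan of taking a solution that is symmetric on the singular line, relating it to Floquet solutions on $\R$ and counting its zeros follows the treatment of Lam\'e--Wangerin functions in \cite{V}. Lemma~\ref{F:zero} uses an elliptic form of the relation of Chambers \cite{Ch}, Lemma~\ref{F:refl} is standard Kotani theory, and Section~\ref{S} adapts the even--odd decomposition of Avron, van Mouche and Simon \cite{AMS}. Besides textbook facts we quote one theorem from \cite{AJS} and one from \cite{Re}. Aubry duality and almost reducibility are not used.

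\section{The Floquet exponent}\label{F}

We write $f^\pm(z)=f(z\pm\gamma)$ and $f^{\pm\pm}(z)=f(z\pm2\gamma)$. ``Periodic'' always refers to the period $2K$, and $\av f$ is the mean of a periodic function over $\R$, or over another horizontal line if so stated.

Let $\lambda=(\lambda_0,\lambda_1)$ be a pair of nonnegative numbers, not both zero, and set
\begin{gather*}
A(z)=\frac{\lambda_0^2\cn^2z+\lambda_1^2\sn^2z}{1-k^2\sn^2\gamma\,\sn^2z},\qquad a(x)=\sqrt{A(x)}\quad\text{for $x\in\R$}.
\end{gather*}
We consider the self-adjoint operators $H_x$, $x\in\R$, in $\ell^2(\Z)$ given by
\begin{gather}\label{F:H}
(H_xy)_n=a(x+(2n+1)\gamma)\,y_{n+1}+a(x+(2n-1)\gamma)\,y_{n-1}.
\end{gather}
Since $\Theta^2(0)\Theta(z+b)\Theta(z-b)=\Theta^2(z)\Theta^2(b)(1-k^2\sn^2b\,\sn^2z)$, a diagonal substitution and a rescaling of $E$ transform \eqref{I:diff} on $x+2\gamma\Z$ into $H_xy=Ey$ with
\begin{gather}\label{F:degree}
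\lambda_1/\lambda_0=\dn((2\nu+1)\gamma).
\end{gather}
Real degrees give the ratios in $[k',1]$. The other positive ratios belong to $(2\nu+1)\gamma\in\ii\R$ or $(2\nu+1)\gamma\in K+\ii\R$. We call $\lambda$ \emph{regular} if $\lambda_0\lambda_1>0$, that is, if $a$ has no real zeros.

The function $A$ is even and elliptic of order at most two, with periods $2K$ and $2\ii K'$, and
\begin{gather}\label{F:Aline}
A(\ii K'+z)=\frac{\lambda_1^2-\lambda_0^2\dn^2z}{k^2(\sn^2z-\sn^2\gamma)} .
\end{gather}
So it has at most simple poles, located at $\ii K'\pm\gamma$.

Unless stated otherwise, $\alpha=\gamma/K$ is irrational. The following facts are standard; see \cite[Chapter~5]{Te} and \cite{DFZ,JM}. The spectrum $\Sigma$ of $H_x$ does not depend on $x$. The integrated density of states $N$ is continuous, ${\rm d}N$ has support $\Sigma$, and on each gap of $\Sigma$ the value of $N$ lies in $\Z+\alpha\Z$. Since $H_x$ is unitarily equivalent to $-H_x$, we have $N(0)=\frac12$. For $m\in\Z\setminus\{0\}$ let
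\begin{gather*}
I_m=\{t\in\R\colon N(t)=\{m\alpha\}\},
\end{gather*}
where $\{m\alpha\}$ is the fractional part. This is a compact interval that does not contain $0$. The gap with label $m$ is \emph{open} if $I_m$ has positive length, and \emph{closed} if $I_m$ is a point.

There is at most one $\ell\in\N_0=\{0,1,2,\dots\}$ such that
\begin{gather}\label{F:ell}
\lambda_1=\lambda_0\dn((2\ell+1)\gamma).
\end{gather}
If there is none we set $\ell=\infty$. For real degree, $\ell$ is finite exactly when $\nu\in\Z+\alpha^{-1}\Z$, and then $\nu$ is equivalent to $\ell$.

\begin{Theorem}\label{F:main}
Let $k\in(0,1)$, let $\alpha\in(0,1)$ be irrational, and let $\lambda_0,\lambda_1\ge0$ be not both zero. Then the gap with label $m$ is open if and only if $|m|\le\ell$. Thus $\Sigma$ consists of $2\ell+1$ intervals if $\ell<\infty$, and $\Sigma$ is a Cantor set with all gaps open if $\ell=\infty$.
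\end{Theorem}

The last sentence follows from the preceding one because $N$ is continuous and the numbers $\{m\alpha\}$ are dense in $(0,1)$. The proof is given in Section~\ref{G} for $\ell<\infty$ and in Section~\ref{L} for $\ell=\infty$.

Let $e_n$ be the standard basis vectors, and let $J_x$ be the restriction of $H_x$ to $\ell^2(\N_0)$. For $E=t+\ii\varepsilon$ with $\varepsilon>0$ we define the periodic functions
\begin{gather*}
M(x)=M(x;E)=\big(e_0,(E-J_x)^{-1}e_0\big),\qquad s=A^+M^{++},\qquad \omega=\frac{\varepsilon}{|\Im s|}.
\end{gather*}
We have $\Im M<0$ and $1/M=E-s$. Therefore,
\begin{gather}\label{F:ImM}
\frac{|\Im M|}{|M|^2}=\varepsilon+|\Im s| .
\end{gather}
The Floquet exponent is
\begin{gather}\label{F:chi}
\chi(E)=\int\log(E-\tau)\,{\rm d}N(\tau)=-\av{\log M},
\end{gather}
with principal logarithms. The second equality is obtained by writing the determinant of a finite section of $E-J_x$ as a telescoping product of ratios of such determinants. We note that $\Im\chi(t+\ii0)=\pi(1-N(t))$.

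For any $E\in\C$ and any $\alpha$, let $\Lambda(E)$ be the top Lyapunov exponent, averaged over $x$, of the transfer matrices
\begin{gather*}
T(x)=\begin{pmatrix}E&-A^-(x)\\1&0\end{pmatrix}
\end{gather*}
over the rotation $x\mapsto x+2\gamma$. Set $L(E)=\Lambda(E)-\av{\log a}$. Then $L\ge0$ because $\det T=A^-$. For irrational $\alpha$ and $\varepsilon>0$, the Thouless formula states that $\Lambda=\Re\chi$. Dividing \eqref{F:ImM} by $|\Im s|=A^+|\Im M^{++}|$ and averaging the logarithm, we obtain Kotani's identity
\begin{gather}\label{F:Kotani}
\av{\log(1+\omega)}=2L(E).
\end{gather}

Avila, Jitomirskaya and Sadel \cite[Theorem~1.5]{AJS} proved that the Lyapunov exponents of an analytic matrix function over a circle rotation are jointly continuous in the function and the frequency at every irrational frequency. The matrices need not be invertible. Hence \emph{$L$ is continuous in $(E,\gamma,\lambda)$ at every point where $\alpha$ is irrational.}

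\begin{Lemma}\label{F:zero}
$L(t)=0$ for every $t\in\Sigma$.
\end{Lemma}
\begin{proof}
First let $\alpha$ be rational with denominator $d\ge3$. The product of $d$ consecutive transfer matrices has determinant $\Pi(x)^2$, where $\Pi(x)=\prod_{n=0}^{d-1}a(x+(2n+1)\gamma)$. Its trace is
\begin{gather*}
\sum_{\mu}(-1)^{|\mu|}E^{d-2|\mu|}\prod_{\{n,n+1\}\in\mu}A(x+(2n+1)\gamma),
\end{gather*}
where $\mu$ runs over the sets of pairwise disjoint edges of the cycle $\Z/d\Z$. This is an elliptic function of $x$ with periods $2K/d$ and $2\ii K'$. Modulo these periods its only possible pole is $x=\ii K'$. At this point only the edges $\{-1,0\}$ and $\{0,1\}$ are singular, and no $\mu$ contains both. So the pole is at most simple, and the trace does not depend on $x$.

Fix $x_0\notin K\mathbb Q$. If $E$ is in the spectrum of the periodic matrix $H_{x_0}$, the trace has modulus at most $2\Pi(x_0)$. Then the spectral radius of the product is at most $3\max\Pi$ for every $x$, so
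\begin{gather*}
\Lambda(E)\le d^{-1}\log(3\max\Pi).
\end{gather*}
Now let the rational frequency tend to the given irrational one. The operators $H_{x_0}$ converge strongly, so we can choose $E\to t$. The upper limit of the right-hand side is at most $\av{\log a}$, as we see from the Riemann sums of $\max\{\log a,-c\}$ by letting $c\to\infty$. By continuity, $L(t)\le0$.
\end{proof}

\begin{Lemma}\label{F:refl}
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $\lambda$ is regular then, for every $x\in\R$ and almost every $t\in\Sigma$,
\begin{gather}\label{F:reflection}
A(x+\gamma)\,M(x+2\gamma;t+\ii0)\,\overline{M(-x;t+\ii0)}=1 .
\end{gather}
\item[$(b)$] If $\lambda$ is not regular then $\Sigma$ has Lebesgue measure zero.
\end{enumerate}
\end{Lemma}
\begin{proof}
The Cauchy transform $\chi'$ has finite boundary values almost everywhere. So Lemma~\ref{F:zero} gives $L(t+\ii\varepsilon)=O(\varepsilon)$ for almost every $t\in\Sigma$. For such $t$, identity \eqref{F:Kotani} and Fatou's lemma show that the set of $x$ with $\Im s\to0$ as $\varepsilon\to0$ has measure zero. By Fubini's theorem there is $x'$ such that $\Im M(x';t+\ii0)\ne0$ for almost every $t\in\Sigma$. This means that $\Sigma$ is contained in the essential support of the absolutely continuous spectrum of $J_{x'}$.

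(a) Remling \cite[Theorem~1.4]{Re} proved that every right limit of a bounded half-line Jacobi matrix, with off-diagonal entries bounded away from zero, is reflectionless on the essential support of the absolutely continuous spectrum of that matrix. Every $H_x$ is a right limit of $J_{x'}$. Since $a$ is even, $M(-x)$ is the Weyl function of the restriction of $H_x$ to $n\le0$, so the reflectionless property is \eqref{F:reflection}.

(b) In this case a subsequence of the off-diagonal entries of $J_{x'}$ is summable. Therefore $J_{x'}$ is a trace class perturbation of a direct sum of finite matrices, and it has no absolutely continuous spectrum; compare Dombrowski \cite{Do}.
\end{proof}

\section{Moments}\label{M}

For $r\in\N_0$ let $\rho_r(x)=(e_0,H_x^{2r}e_0)$. This is a sum over the closed walks of length $2r$ in $\Z$ that start at $0$. A walk that crosses the edge $\{n,n+1\}$ exactly $2j$ times receives the factor $A(x+(2n+1)\gamma)^j$ from this edge. So $\rho_r$ is an even elliptic function. We compare these functions with
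\begin{gather*}
\phi_n(z)=\frac1{1-k^2\sn^2(2n\gamma)\sn^2z},\qquad n\in\N_0 .
\end{gather*}
We have $\phi_0=1$, and for $n\ge1$ the poles of $\phi_n$ are simple and located at $\ii K'\pm2n\gamma$.

\begin{Lemma}\label{M:span}
The functions $\rho_r$, $r\in\N_0$, span the same linear space as the functions $\phi_n$ with $n\in\N_0$, $n\le\ell$.
\end{Lemma}
\begin{proof}
Poles of $\rho_r$ can occur only at the points $z=\ii K'-2n\gamma$, $n\in\Z$. At such a point only the two edges adjacent to $n$ can have a singular weight. By evenness we may assume that $n\ge0$.

Let $n=0$. A closed walk is a sequence of excursions from $0$. The excursions of a given length to the right have a total weight $f(z)$ with at most a simple pole at $\ii K'$, because each of them crosses $\{0,1\}$ exactly twice. Those to the left have total weight $f(2\ii K'-z)$. The sum of these two functions is regular at $\ii K'$, and hence so is $\rho_r$.

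Let $n\ge1$. Only walks that visit $n$ can contribute to a pole, so there is no pole if $r<n$. We cut such a walk at its first and last visit to $n$. The middle parts of length $2j$ add up to $\rho_j(z+2n\gamma)$, which is regular at our point. The two outer parts together cross $\{n-1,n\}$ exactly twice, do not cross $\{n,n+1\}$, and cross each edge between $0$ and $n-1$ at least twice. Therefore the pole is at most simple, and its residue contains the factor
\begin{gather*}
\beta_n=\Big(\operatorname*{Res}_{z=\ii K'-\gamma}A(z)\Big)\prod_{j=1}^{n-1}A(\ii K'-(2j+1)\gamma).
\end{gather*}
If $r=n$ there is just one such walk, and the residue equals $\beta_n$. By \eqref{F:Aline}, $\beta_n\ne0$ if and only if $n\le\ell$. By Liouville's theorem, $\rho_r$ is a linear combination of the $\phi_n$ with $n\le\min\{r,\ell\}$, and for $r\le\ell$ the coefficient of $\phi_r$ is not zero.
\end{proof}

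We introduce the operator
\begin{gather*}
Dg=A^+g^{++}-A^-g^{--},
\end{gather*}
which satisfies $\av{fDg}=-\av{gDf}$ for periodic $f$ and $g$. Define $\kappa_0=1$ and $\kappa_r^+(x)=2a^+(x)(e_0,H_x^{2r-1}e_1)$ for $r\ge1$. These functions are also polynomials in translates of $A$. From $H_xe_0=a^+e_1+a^-e_{-1}$ we get
\begin{gather}\label{M:rec}
\kappa_r^++\kappa_r^-=2\rho_r,\qquad
\kappa_{r+1}^+-\kappa_{r+1}^-=2\big(H_xe_0,H_x^{2r}(a^+e_1-a^-e_{-1})\big)=2D\rho_r .
\end{gather}

Let $S$ be the strip $0<\Im z<2K'$. We call a function on $S$ \emph{symmetric} if $f(2\ii K'-z)=f(z)$, and \emph{antisymmetric} if $f(2\ii K'-z)=-f(z)$. A periodic analytic function $f=\sum f_n\ee^{\ii\pi nz/K}$ is antisymmetric if and only if
\begin{gather}\label{M:anti}
f_{-n}=-q^{2n}f_n\quad\text{for all $n\in\Z$},\qquad\text{where } q=\ee^{-\pi K'/K}.
\end{gather}
It is then odd with respect to both $\ii K'$ and $K+\ii K'$.

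\begin{Lemma}\label{M:ince}
Let $\ell=\infty$ and $t\ne0$. Let $g$ and $P$ be periodic analytic functions in $S$ with
\begin{gather}\label{M:sym}
P^++P^-=2tg,\qquad 2Dg=t(P^+-P^-).
\end{gather}
If $P$ is antisymmetric then $g=0$.
\end{Lemma}
\begin{proof}
We take means over a line $\Im z=\delta$, where $\delta>0$ is so small that $\max|\sn z|<1/k$ on this line. Set $f=P^+-P^-$. By \eqref{M:rec} and \eqref{M:sym},
\begin{align*}
2t^2\av{\rho_rf}&=4t\av{\rho_rDg}=-4t\av{gD\rho_r}
=-\av{(P^++P^-)(\kappa_{r+1}^+-\kappa_{r+1}^-)}\\
&=\av{(P^+-P^-)(\kappa_{r+1}^++\kappa_{r+1}^-)}=2\av{\rho_{r+1}f}.
\end{align*}
Since $\av{\rho_0f}=\av f=0$, all these means vanish. By Lemma~\ref{M:span}, the function $\xi\mapsto\av{f/(1-\xi\sn^2z)}$ vanishes at the infinitely many points $\xi=k^2\sn^2(2n\gamma)$. It is analytic in a disk about $0$ of radius larger than $k^2$, so it vanishes identically. Thus $\av{f\sn^{2j}z}=0$ for all $j\in\N_0$.

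For $|\Im z|<K'$, $\cos(\pi nz/K)$ is an analytic function of $\sn^2z\in\C\setminus[k^{-2},\infty)$. By Runge's theorem, $\av{f\cos(\pi nz/K)}=0$, that is, $f_{-n}=-f_n$. Since $f_n=2\ii\sin(\pi n\alpha)P_n$, we find $P_{-n}=P_n$. Together with \eqref{M:anti} this gives $P=0$, and hence $g=0$.
\end{proof}

\section{The finite-gap case}\label{G}

\begin{proof}[Proof of Theorem~\ref{F:main} for $\ell<\infty$]
By \eqref{F:ell}, $\lambda$ is regular. The diagonal Green's function $G(x;E)=(e_0,(E-H_x)^{-1}e_0)$ equals $\sum_r\rho_r(x)E^{-2r-1}$ for large $|E|$. By Lemma~\ref{M:span} and analytic continuation, $G(\cdot;E)$ is a linear combination of $\phi_0,\dots,\phi_\ell$ for every $E\notin\Sigma$. So it has at most $2\ell$ zeros per period unless it vanishes identically.

Let $E$ lie in an open gap with label $m$. Let $u$ and $v$ be the solutions of $H_xy=Ey$ that decay at $+\infty$ and $-\infty$, respectively. Locally they can be chosen real and analytic in $x$. Let $Z$ be the set of $x$ modulo $2K$ for which $u_0=0$. Then $u_1$ vanishes exactly on $Z-2\gamma$, which is disjoint from $Z$. Hence $Z$ is not the whole circle, and it is finite. Since $a$ is even, $v_0$ vanishes exactly on $-Z$. The sets $Z$ and $-Z$ are disjoint because $u$ and $v$ are linearly independent. As $G$ is $u_0v_0$ divided by a Wronskian, we obtain $|Z|\le\ell$.

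Let $f(x)$ be $1$ if $u_0u_1<0$ and $0$ otherwise. Since $u_1/u_0=a^+M^{++}$, equation \eqref{F:chi} shows that $\av f=1-N(E)$. The function $f$ can jump only on $Z\cup(Z-2\gamma)$. For $x$ near a point $z\in Z$ the numbers $u_1$ and $u_{-1}$ have opposite signs, so the jumps of $f$ at $z$ and at $z-2\gamma$ are opposite. Therefore each $z\in Z$ contributes $0$ or $\pm\alpha$ to $\av f$ modulo $1$. It follows that $|m|\le|Z|\le\ell$.

Thus $\Sigma=-\Sigma$ is a finite union of intervals with $2j$ gaps, where $j\le\ell$. From $1/G(x)=1/M(-x)-s(x)$ and \eqref{F:reflection} we get $\Re G(x;t+\ii0)=0$ almost everywhere on $\Sigma$. In each gap $G$ is a monotone function of $E$. The exponential representation of the Herglotz function $-G$ now gives
\begin{gather*}
G(x;E)=U(E)^{-1/2}\prod_{i=1}^{2j}(E-\mu_i(x)),
\end{gather*}
where $U$ is the monic polynomial whose zeros are the $4j+2$ end points of the intervals, and $\mu_i(x)$ lies in the closure of the $i$th gap. Since $G$ and $U^{1/2}$ are odd in $E$, the product is an even monic polynomial of degree $2j$. So the $\rho_r$ span a space of dimension at most $j+1$. Lemma~\ref{M:span} gives $j=\ell$, and hence all labels $\pm1,\dots,\pm\ell$ belong to open gaps.
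\end{proof}

\section{Products of Floquet solutions}\label{P}

In this section and the next we fix $m\ne0$ and assume that
\begin{gather}\label{P:hyp}
\text{$\lambda$ is regular},\quad \text{$\alpha$ is Diophantine},\quad E=t+\ii\varepsilon,\quad t\ne0,\quad\varepsilon>0,\quad \Im\chi(E)=\pi(1-\{m\alpha\}).
\end{gather}
Diophantine means that $\operatorname{dist}(n\alpha,\Z)\ge cn^{-p}$ for some $c,p>0$ and all $n\ge1$. None of our estimates will depend on $c$ or $p$.

Let $H_xy=Ey$ and $H_x\tilde y=\bar E\tilde y$. We define a function $g$ on $x+2\gamma\Z$ by $g(x+2n\gamma)=y_n\tilde y_n$. At the points $z=x+(2n+1)\gamma$ we define
\begin{gather*}
P(z)=a(z)(y_{n+1}\tilde y_n+y_n\tilde y_{n+1}),\qquad
Q(z)=\ii\varepsilon\,a(z)(y_{n+1}\tilde y_n-y_n\tilde y_{n+1}).
\end{gather*}
We denote the triple $(g,P,Q)$ by $y\otimes\tilde y$. It satisfies the real system
\begin{gather}\label{P:sys}
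P^++P^-=2tg,\qquad Q^+-Q^-=-2\varepsilon^2g,\qquad 2Dg=t(P^+-P^-)-(Q^++Q^-).
\end{gather}
The first two equations are immediate, and the third follows from
\begin{gather*}
2Dg(x)=Ey_0(a^+\tilde y_1-a^-\tilde y_{-1})+\bar E\tilde y_0(a^+y_1-a^-y_{-1}).
\end{gather*}
A solution of \eqref{P:sys} along the progression is determined by the four values $g,P^+,Q^+,g^{++}$ at one point. These values correspond to the four products $y_i\tilde y_j$, $i,j\in\{n,n+1\}$, by a linear map which is bounded together with its inverse, uniformly in $n$. So the solutions of \eqref{P:sys} form the tensor product of the two solution spaces.

Let $u$ and $v$ be the solutions of $H_xy=Ey$ that decay at $+\infty$ and $-\infty$. Then $u_1/u_0=a^+(x)M(x+2\gamma)$ and $v_0/v_1=a^+(x)M(-x)$.

\begin{Lemma}\label{P:l}
Assume \eqref{P:hyp}.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] System \eqref{P:sys} has a periodic analytic solution $X_1=(g_1,P_1,Q_1)$ on $\R$ such that $g_1$ has no real zeros and has winding number $m$ over a period. A continuous argument of $g_1$ satisfies $|\arg g_1^{++}-\arg g_1|\le2\pi(|m|+1)$.
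\item[$(b)$] Every continuous periodic solution $(g,P,Q)$ of \eqref{P:sys} on $\R$ has the form $c_1X_1+c_2\overline{X_1}$ with constants $c_1,c_2$, and it satisfies
\begin{gather}\label{P:rel}
|s|^2g-(\Re s)P^++\varepsilon^{-1}(\Im s)Q^++A^+g^{++}=0 .
\end{gather}
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The function $f(x)=\log M(x+2\gamma)-\overline{\log M(-x)}$ is periodic and analytic on $\R$, and $-2\pi<\Im f<0$. By \eqref{F:chi} and \eqref{P:hyp}, $\ee^{\av f}=\ee^{2\pi\ii m\alpha}$. Since $\alpha$ is Diophantine, the equation $\varphi^{++}-\varphi=f-\av f$ has a periodic analytic solution, given by a Fourier series. Set
\begin{gather*}
g_1(x)=\ee^{\ii\pi mx/K+\varphi(x)} .
\end{gather*}
This function has the stated properties, and $g_1^{++}/g_1=\ee^f=u_1\bar v_1/(u_0\bar v_0)$. So, if we normalize $u_0\bar v_0=g_1(x)$, then $u_n\bar v_n=g_1(x+2n\gamma)$ for all $n$. The other components of $u\otimes\bar v$ are given by the periodic analytic functions
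\begin{gather*}
P_1^+=g_1\big(s+1/\overline{M(-x)}\big),\qquad Q_1^+=\ii\varepsilon g_1\big(s-1/\overline{M(-x)}\big).
\end{gather*}

(b) Along a progression we expand the given solution in the basis $u\otimes\bar u$, $u\otimes\bar v=X_1$, $v\otimes\bar u=\overline{X_1}$, $v\otimes\bar v$. Consider the linear functional that takes $y\otimes\tilde y$ to the product of the Wronskians of $u$, $y$ and of $\bar u$, $\tilde y$. It can be evaluated at any $n$. Letting $n\to\infty$ we see that it vanishes on bounded solutions. So $v\otimes\bar v$ does not occur in the expansion. At $n=0$ the functional equals $|u_0|^2(sy_0-a^+y_1)(\bar s\tilde y_0-a^+\tilde y_1)$, which is $|u_0|^2$ times the left-hand side of \eqref{P:rel}. This proves \eqref{P:rel}. Using $v$ and $n\to-\infty$ we find that $u\otimes\bar u$ does not occur either. The remaining coefficients $c_1(x)$, $c_2(x)$ are continuous and have the periods $2K$ and $2\gamma$, so they are constant.
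\end{proof}

\section{Analytic continuation and zeros}\label{AC}

We now show that a suitable combination of $X_1$ and $\overline{X_1}$ extends across the line $\Im z=K'$, although the translates of the poles of $A$ are dense on this line.

\begin{Theorem}\label{AC:t}
Assume \eqref{P:hyp}. There is a periodic solution $(g,P,Q)$ of \eqref{P:sys} which is analytic in the closed strip $\bar S$ and has the following properties.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $g$ and $P$ are antisymmetric, and $Q$ is symmetric.
\item[$(b)$] $g$ has no zeros on the boundary of $S$, and exactly $2|m|$ zeros per period in $S$.
\item[$(c)$] On $\R$ we have $|\arg g^{++}-\arg g|\le2\pi(|m|+2)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
System \eqref{P:sys} is invariant under $(g,P,Q)(z)\mapsto(g,P,-Q)(-z)$. Adding to $X_1$ its image we obtain a solution $(g_2,P_2,Q_2)$ with $g_2$, $P_2$ even and $Q_2$ odd. We have $g_2\ne0$ because $g_1(x)$ and $-g_1(-x)$ have different winding numbers. All three components have mean zero. For $g_2$ and $P_2$ this follows from the first two equations in \eqref{P:sys}.

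For a periodic function $f=\sum_{n\ne0}f_n\ee^{\ii\pi nz/K}$ which is analytic near $\R$, set
\begin{gather*}
(\mathcal Cf)(z)=\sum_{n\ne0}\frac{f_n}{1-q^{2n}}\,\ee^{\ii\pi nz/K}.
\end{gather*}
This series converges in a neighborhood of $\bar S$, and $(\mathcal Cf)(z)-(\mathcal Cf)(z+2\ii K')=f(z)$ near $\R$. The map $\mathcal C$ commutes with real translations. It takes even functions to antisymmetric ones and odd functions to symmetric ones.

Let $g=\mathcal Cg_2\ne0$, $P=\mathcal CP_2$ and $Q_0=\mathcal CQ_2$. They satisfy the first two equations in \eqref{P:sys}. The error in the third equation,
\begin{gather*}
\mathcal E=2Dg-t(P^+-P^-)+Q_0^++Q_0^-,
\end{gather*}
satisfies $\mathcal E(z)=\mathcal E(z+2\ii K')$ near $\R$. So it extends to an elliptic function. Its only possible poles are simple poles at $\ii K'$ and $\ii K'\pm2\gamma$. The latter two are absent because $g(\ii K')=0$. An elliptic function with at most one simple pole is constant. Hence $Q=Q_0-\frac12\mathcal E$ gives a solution of \eqref{P:sys} with property (a).

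By Lemma~\ref{P:l}, $g=c_1g_1+c_2\overline{g_1}$ on $\R$. Suppose that $|c_1|=|c_2|$. Then a nonzero constant multiple of $g$ is real on $\R$. Since $g(x+2\ii K')=-g(-x)$, it is real on both boundary lines of $S$. Being periodic, it is constant by the maximum principle, and being antisymmetric, it is zero. This is a contradiction.

Therefore $|c_1|\ne|c_2|$. So $g$ is the product of $c_1g_1$ or $c_2\overline{g_1}$ and a function with positive real part. This proves (c), and it shows that $g$ has no real zeros and has winding number $\pm m$. The winding number on the upper boundary line is the opposite one. Now (b) follows from the argument principle.
\end{proof}

The function $g$ has zeros of odd order at $\ii K'$ and $K+\ii K'$, and its other zeros form symmetric pairs. So it has the same zeros in $S$ as a trigonometric polynomial
\begin{gather}\label{AC:B}
B(z)=\sin\frac{\pi(z-\ii K')}K\prod_{j=1}^{|m|-1}\Big(\cos\frac{\pi(z-\ii K')}K-b_j\Big),\qquad |b_j|\le\cosh\frac{\pi K'}K,
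\end{gather}
all of whose zeros lie in $S$. A symmetric periodic function without zeros has winding number zero on the line $\Im z=K'$. Therefore, $g=B\ee^F$ with $F$ periodic, symmetric and analytic in $\bar S$. We do not estimate $F$ itself. Instead we work with
\begin{gather*}
\Phi=\tfrac12(F^+-F^-),\qquad \tilde P=P\ee^{-(F^++F^-)/2},\qquad \tilde Q=Q\ee^{-(F^++F^-)/2}.
\end{gather*}
The functions $\Phi$ and $\tilde P$ are antisymmetric, and $\tilde Q$ is symmetric.

\begin{Lemma}\label{AC:l}
Let $k$ and $m$ be fixed, and consider a sequence of parameters $(E,\gamma,\lambda)$ satisfying \eqref{P:hyp} for which $|E|$, $1/|t|$, $\lambda_0$, $\lambda_1$ are bounded.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] The functions $\Phi$ and $\tilde P$ are uniformly bounded on compact subsets of $S$.
\item[$(b)$] If $L(E)\to0$ then $\tilde Q\to0$ uniformly on compact subsets of $S$.
\end{enumerate}
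\end{Lemma}
\begin{proof}
We denote by $C$ constants that are the same for all terms of the sequence.

(a) Up to a constant factor, $B$ is a product of $2|m|$ functions $\sin(\pi(z-z_j)/2K)$ with $z_j\in S$. The argument of each of them is monotone on $\R$ and changes by $\pi$ over a period. So $|\arg B^{++}-\arg B|\le2\pi|m|$ on $\R$. With Theorem~\ref{AC:t}(c) this gives $|\Im\Phi|\le C$ on $\R$. By \eqref{M:anti} we have $\Phi_0=0$ and, for $n>0$,
\begin{gather*}
|\Phi_{-n}|=q^{2n}|\Phi_n|,\qquad |\Phi_n-\overline{\Phi_{-n}}|\ge(1-q^2)|\Phi_n| .
\end{gather*}
The numbers $\Phi_n-\overline{\Phi_{-n}}$ are the Fourier coefficients of $2\ii\Im\Phi$. By Parseval's identity,
\begin{gather}\label{AC:L2}
\av{|\Phi|^2}\le C\qquad\text{on both boundary lines of $S$}.
\end{gather}
Hence $\Phi$ is uniformly bounded on compact subsets of $S$.

Solving \eqref{P:sys} for $P$ and $Q$ we obtain
\begin{gather*}
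tP-Q=\big(|E|^2g+Dg\big)^-,\qquad tP+Q=\big(|E|^2g-Dg\big)^+ .
\end{gather*}
Let $g^*(z)$ be the largest of the four numbers $|g(z\pm\gamma)|$, $|g(z\pm3\gamma)|$. On each horizontal line in $\bar S$ other than $\Im z=K'$ the functions $A$ are uniformly bounded, and so
\begin{gather}\label{AC:PQ}
|P|+|Q|\le Cg^* .
\end{gather}
The difference $F(z+j\gamma)-\frac12(F^++F^-)(z)$ equals $\pm\Phi(z)$ for $j=\pm1$, and it equals $\pm(\Phi+2\Phi^{\pm\pm})(z)$ for $j=\pm3$. Since $|B|\le C$ in $\bar S$, it follows that
\begin{gather}\label{AC:gstar}
g^*\big|\ee^{-(F^++F^-)/2}\big|\le C\exp\big(2|\Phi^{--}|+|\Phi|+2|\Phi^{++}|\big).
\end{gather}
So $\tilde P$ is uniformly bounded on each horizontal line in $S$ other than $\Im z=K'$. The maximum principle completes the proof of (a).

(b) On $\R$, \eqref{P:rel} and \eqref{AC:PQ} give $|Q^+|\le C\omega(1+|s|^2)(g^*)^+$. By \eqref{F:ImM},
\begin{gather*}
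\omega|s|^2=\frac{\varepsilon A^+|M^{++}|^2}{|\Im M^{++}|}=\frac{\varepsilon A^+}{\varepsilon+|\Im s^{++}|}\le A^+\omega^{++}.
\end{gather*}
Combining this with \eqref{AC:PQ} we obtain
\begin{gather}\label{AC:Q}
|Q|\le C\,\Omega\,g^*\quad\text{on $\R$},\qquad\text{where }\Omega=\min\{1,\omega^-+\omega^+\}.
\end{gather}
By \eqref{F:Kotani}, $\omega\to0$ in measure. Therefore $\av{\log\Omega}\to-\infty$.

The function $\log|\tilde Q|$ is subharmonic on the closed annulus $\bar S/2K\Z$. By \eqref{AC:gstar} and \eqref{AC:Q}, it is at most $C+2|\Phi^{--}|+|\Phi|+2|\Phi^{++}|+\log\Omega$ on $\R$. By symmetry the reflected bound holds on the upper boundary. For $z$ in a compact subset of $S$ the Poisson kernel of the annulus lies between two positive constants. So \eqref{AC:L2} gives $\log|\tilde Q(z)|\le C+c\av{\log\Omega}$ with a constant $c>0$, and this tends to $-\infty$.
\end{proof}

\section{The limit at a closed gap}\label{L}

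\begin{proof}[Proof of Theorem~\ref{F:main} for $\ell=\infty$]
Now $\alpha$ is any irrational number, and $\lambda$ need not be regular. Suppose that $I_m=\{t_0\}$. Then $t_0\in\Sigma$ and $t_0\ne0$.

\emph{Approximation.} Let $0<\delta<|t_0|$. We have $N(t_0-\delta)<\{m\alpha\}<N(t_0+\delta)$. So there is $\varepsilon\in(0,\delta)$ such that
\begin{gather*}
\Im\chi(t_0-\delta+\ii\varepsilon)>\pi(1-\{m\alpha\})>\Im\chi(t_0+\delta+\ii\varepsilon).
\end{gather*}
The measure ${\rm d}N$ depends weakly continuously on $(\gamma,\lambda)$ because its moments do. Therefore, we can change $(\gamma,\lambda)$ by less than $\delta$ so that $\alpha$ becomes Diophantine, $\lambda$ becomes regular, and these inequalities remain true. By the intermediate value theorem, \eqref{P:hyp} then holds for some $t$ with $|t-t_0|<\delta$.

Letting $\delta\to0$ we obtain a sequence of parameters that satisfy \eqref{P:hyp} and converge to $(t_0,\gamma,\lambda)$. Along this sequence $L(E)\to0$, by Lemma~\ref{F:zero} and the continuity of $L$. By \eqref{AC:B} and Lemma~\ref{AC:l} we may assume that $B$, $\Phi$ and $\tilde P$ converge locally uniformly in $S$, while $\tilde Q\to0$. From now on $B$, $\Phi$, $\tilde P$ denote the limits. They are periodic, analytic and antisymmetric, and $B$ still has the form \eqref{AC:B}. In particular, $B$ has finitely many zeros per period. Set $R=\ee^\Phi$. Dividing the first and third equations in \eqref{P:sys} by $\ee^F$ and passing to the limit, we find
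\begin{gather}
R^+\tilde P^++\tilde P^-/R^-=2t_0B,\label{L:1}\\
2A^+(R^+)^2B^{++}-2A^-(R^-)^{-2}B^{--}=t_0\big(R^+\tilde P^+-\tilde P^-/R^-\big).\label{L:2}
\end{gather}

\emph{The discriminant.} The function
\begin{gather*}
\Delta=\tilde P^2-4AB^+B^-
\end{gather*}
is periodic and symmetric. It is analytic in $S$ because $B(\ii K')=0$. Multiplying \eqref{L:2} by $2B$ and using \eqref{L:1} we obtain
\begin{gather}\label{L:Delta}
(R^+)^2\Delta^+=(R^-)^{-2}\Delta^- .
\end{gather}
So the set of zeros of $\Delta$ is invariant under translation by $2\gamma$ and by $2K$. Hence either $\Delta$ vanishes identically or it has no zeros.

Suppose that $\Delta$ vanishes identically. The progressions $\ii K'+2\gamma\Z$ and $K+\ii K'+2\gamma\Z$ are disjoint modulo $2K$, and they contain no pole of $A$. Each of them is invariant under $z\mapsto2\ii K'-z$ modulo $2K$, and this map interchanges the two zeros of $A$, counted with multiplicity. So we can choose $z_0\in\{\ii K',K+\ii K'\}$ such that $A$ is finite and nonzero on $z_0+2\gamma\Z$. By antisymmetry, $\tilde P(z_0)=0$ and $B(z_0-\gamma)=-B(z_0+\gamma)$. Then $\Delta(z_0)=0$ gives $B(z_0\pm\gamma)=0$. Equations \eqref{L:1} and \eqref{L:2} at $z_0+\gamma,z_0+3\gamma,\dots$ now show successively that $\tilde P(z_0+2n\gamma)=0$ and $B(z_0+(2n+1)\gamma)=0$ for all $n\ge1$. So $B$ has infinitely many zeros per period, which is impossible.

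\emph{Conclusion.} Thus $\Delta$ has no zeros, and $\Delta=\ee^{2\psi}$ with $\psi$ periodic and symmetric. By \eqref{L:Delta} the function $\Phi^++\Phi^-+\psi^+-\psi^-$ is constant. Its mean over a horizontal line is zero, so it vanishes. We may therefore define
\begin{gather*}
F=-(\psi+\Phi)^+=-(\psi-\Phi)^-,\qquad g=B\ee^F,\qquad P=\tilde P\ee^{-\psi}.
\end{gather*}
Then $P^\pm=(R^\pm)^{\pm1}\tilde P^\pm\ee^F$ and $g^{\pm\pm}=(R^\pm)^{\pm2}B^{\pm\pm}\ee^F$. So \eqref{L:1} and \eqref{L:2} turn into \eqref{M:sym} with $t=t_0$. The function $P$ is antisymmetric and $g\ne0$. This contradicts Lemma~\ref{M:ince}, and the proof is complete.
\end{proof}

\section{The measure of the spectrum}\label{S}

The next theorem gives the Lebesgue measure $|\Sigma|$ for all non-real degrees in \eqref{F:degree}, and also for $\nu=-\frac12$. We do not determine $|\Sigma|$ when $k'<\lambda_1/\lambda_0<1$.

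\begin{Theorem}\label{S:t}
Let $k\in(0,1)$ and let $\alpha$ be irrational.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $\lambda_0\le\lambda_1$ then $\Sigma$ is a Cantor set of measure $4\lambda_0$.
\item[$(b)$] If $\lambda_1\le k'\lambda_0$ then $\Sigma$ is a Cantor set of measure $4\lambda_1/\dn\gamma$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Since $k'<\dn((2j+1)\gamma)<1$ for all $j\in\N_0$, we have $\ell=\infty$ in both cases. By Theorem~\ref{F:main} all gaps are open. Let $x_0=0$ in case (a) and $x_0=K$ in case (b), and set $a_0=a(x_0)$. We have to show that $|\Sigma|=4a_0$. If $a_0=0$ this is Lemma~\ref{F:refl}(b).

The operator $H_{x_0+\gamma}$ commutes with the reflection $n\mapsto-1-n$. Its even and odd parts are $J_\pm=J_{x_0+\gamma}\pm a_0(e_0,\cdot)e_0$, so the spectra of $J_\pm$ lie in $\Sigma$. With $M=M(x_0+\gamma;E)$ we set
\begin{gather*}
\Psi(E)=\frac{1-a_0M}{1+a_0M}=1-2a_0\big(e_0,(E-J_-)^{-1}e_0\big)
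=\Big(1+2a_0\big(e_0,(E-J_+)^{-1}e_0\big)\Big)^{-1}.
\end{gather*}
This function has neither zeros nor poles outside $\Sigma$. So it has a constant sign on each component of $\R\setminus\Sigma$.

We claim that this sign is positive. For the unbounded components this is clear. For the gap with label $m$ we let $\lambda_0$ decrease to $0$ in case (a), and $\lambda_1$ in case (b). By Theorem~\ref{F:main} the gap is open all along this path, including its end point. A perturbation of the operators $H_x$ of norm at most $\delta$ moves $\Sigma$ by at most $\delta$ and changes $N(t)$ to a value between $N(t-\delta)$ and $N(t+\delta)$. So a point of the gap stays in the gap with the same label for nearby $\lambda$, and $\Psi$ at this point depends continuously on $\lambda$. Hence the sign of $\Psi$ on the gap is constant along the path. At the end point $a_0=0$ and $\Psi=1$. This proves the claim.

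Let $a_0>0$. Then $\lambda$ is regular, and $\Psi$ is a Herglotz function with $\Psi(E)=1-2a_0/E+O(E^{-2})$ as $E\to\infty$. Its exponential representation gives
\begin{gather*}
2a_0=\frac1\pi\int_\R\arg\Psi(t+\ii0)\,{\rm d}t .
\end{gather*}
By the claim, the integrand vanishes outside $\Sigma$. Equation \eqref{F:reflection} with $x=x_0-\gamma$ states that $|a_0M|=1$ almost everywhere on $\Sigma$. So $\Psi(t+\ii0)$ is purely imaginary, and the integrand equals $\pi/2$, almost everywhere on $\Sigma$. Therefore $2a_0=\frac12|\Sigma|$.
\end{proof}

\end{document}
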